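# The MeatAxe in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that takes $k$ matrices of size $n\times n$ over $\mathbb F_q$ and computes a composition series of the module they define. It also finds the isomorphism classes and endomorphism fields of the factors. The expected cost is $\tilde O(kn^\omega+n^2\log q)$ field operations on every input, and no source of random algebra elements is assumed. The main tool holds over every field: after $O(\log^2N)$ random multiplications, any generating set of an $N$-dimensional algebra spans the algebra by words of length $O(\log N)$. This also lowers the cost of equivalence and minimization of weighted automata from $O(kn^3)$ to $\tilde O(kn^\omega)$.

## 1. Introduction

Let $x_1,\dots,x_k$ be $n\times n$ matrices over a field $F$, let $A$ be the unital algebra they generate, and let $V=F^n$. A basic problem of computational representation theory is to decide whether the $A$-module $V$ is simple, and to find its composition factors. Over finite fields this is done in practice by Parker's MeatAxe [P].

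Glasby and Praeger [GP] estimated the density of the matrices that are useful to the MeatAxe, the *$f$-cyclic* matrices. They showed how to recognize one in nearly the time of a matrix multiplication, and asked whether their results could lead to a better MeatAxe. We show that the entire computation can be done in essentially that time.

**Conventions.** Fix $\omega\in(2,3]$ such that $n\times n$ matrices over any field can be multiplied in $O(n^\omega)$ operations. One can take $\omega<2.38$. Bases, kernels and inverses then also cost $O(n^\omega)$ [IMH]. Cost means the number of operations in $F$. Drawing a random bit, or a random element of a finite $F$, counts as one operation. The symbol $\tilde O$ hides powers of $\log n$, and $\log=\log_2$. A Las Vegas algorithm is always correct, and we bound its expected cost. Algebras are associative and unital. For subspaces $E,E'$ of an algebra, $EE'$ is the span of the products. We assume $n\ge2$.

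### Previous results

Two obstacles have stood in the way of a fast, provable MeatAxe.

*Random elements.* The analyses of Holt and Rees [HR] and of Ivanyos and Lux [IL] assume uniformly random elements of $A$, as do applications of the density estimates in [GP, CP]. Eberly and Giesbrecht [EG] find primitive idempotents, and decompose semisimple algebras, at about the cost of $n\times n$ linear algebra and polynomial factorization. Their bounds also exclude the cost of generating random elements of $A$.

Rónyai's polynomial-time algorithm [R] is unconditional, but it uses a basis of $A$, which can have $n^4$ entries. Long random products of the generators are expensive too. Words of length of order $n$ can be needed to span $A$; see [Sh] for an upper bound $O(n\log n)$.

*Spinning.* Each attempt of the MeatAxe computes the submodule generated by a vector. For $k=1$ this costs $\tilde O(n^\omega)$ by Keller-Gehrig [KG]. For several generators the standard bound is $O(kn^3)$. The same computation gives the $O(kn^3)$ bounds for equivalence and minimization of weighted automata; see [K] for their history and [CPRM] for a recent account.

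In addition, a composition series may require about $n$ splittings. So even with free random elements, the MeatAxe gives a bound of order $kn^4$. I know of no earlier unconditional irreducibility test of even cubic cost for two generators, and of no earlier spinning algorithm for two dense matrices with exponent below $3$.

### New results

**Theorem 1.** *There is a Las Vegas algorithm that, given $x_1,\dots,x_k\in M_n(\mathbb F_q)$, computes the following at expected cost $\tilde O(kn^\omega+n^2\log q)$:*

*(a) a composition series of $V$;*

*(b) the partition of its factors into isomorphism classes, with isomorphisms from one member of each class to the others;*

*(c) a generator of the endomorphism field of that member.*

In particular, the algorithm decides irreducibility and absolute irreducibility, and determines $A/\operatorname{rad}A$ as a product of matrix algebras. The term $n^2\log q$ comes from polynomial factorization. Already for $k=1$ the output reveals whether $x_1$ is singular, a problem for which no exponent better than that of matrix multiplication is known.

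The next two theorems hold over every field.

**Theorem 2.** *Let $A$ be an algebra of dimension at most $N\ge2$, given by a list of generators, and let $0<\varepsilon<1$. One can append $1$ and $O(\log N\cdot\log(N/\varepsilon))$ further elements to the list so that, with probability at least $1-\varepsilon$, the words of length $O(\log(N/\varepsilon))$ in the new list span $A$. Each further element is the product of two randomly chosen sums of earlier elements.*

**Theorem 3.** *Given $x_1,\dots,x_k\in M_n(F)$ and a subspace $U\subseteq V$, a Las Vegas algorithm computes the submodule $AU$, and the largest submodule contained in $U$, at expected cost $O((k+\log^2n)\,n^\omega\log n)$. The same bound holds for equivalence and minimization of $F$-weighted automata with $n$ states and $k$ letters.*

Theorem 2 is an analogue for algebras of the results on random generation in black-box groups [B, D]. Those algorithms use a number of multiplications polynomial in $\log|G|$, which for a matrix group can be of order $n^2\log q$. Here the number is polynomial in $\log\dim A$.

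### Outline and sources of ideas

Sections 2 and 3 prove Theorems 2 and 3. They also produce cheap random elements of $A$ that avoid any given proper subspace with constant probability. These elements need not be close to uniform. Section 4 shows that they nevertheless split every imprimitive idempotent, though possibly very unevenly. Sections 5 and 6 use such splittings to find a simple subquotient in the *middle* of $V$, so that the recursion has logarithmic depth.

Lemma 5 is a version, for arbitrary fields and weak randomness, of rank concentration from polynomial identity testing [ASS, FGS]. Random subsums are the additive form of random subproducts [BLS]. The use of primitive idempotents follows [EG, IL], and the final certificate is Norton's test [P, HR]. I have not optimized constants or logarithmic factors.

## 2. A concentration lemma

A random element $y$ of a vector space $E$ is **$c$-spread** in $E$ if $\Pr[y\notin E']\ge c$ for every proper subspace $E'$ of $E$. A **random subsum** of a list $y_1,\dots,y_r$ is $\sum\epsilon_iy_i$, with independent uniform $\epsilon_i\in\{0,1\}$.

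**Lemma 4.** *(i) A random subsum of a list is $\frac12$-spread in the span of the list.*

*(ii) Let $y_1,\dots,y_r$ be independent, with $y_i$ being $c_i$-spread in $E_i$. If $\mu$ is multilinear on $E_1\times\dots\times E_r$, then $\mu(y_1,\dots,y_r)$ is $c_1\cdots c_r$-spread in the span of the values of $\mu$.*

*Proof.* Let $E'$ be a proper subspace of the relevant span. In (i), some $y_i$ lies outside $E'$. Given the other coefficients, at most one value of $\epsilon_i$ puts the sum in $E'$. In (ii), the $y$ with $\mu(y,E_2,\dots,E_r)\subseteq E'$ form a proper subspace of $E_1$. Condition on a value of $y_1$ outside it and use induction. ∎

**Lemma 5.** *For each $c\in(0,1]$ there is $\gamma=\gamma(c)\in(0,\frac12)$ with the following property. Let $\mu:E\times\dots\times E\to W$ be $m$-linear, with $\dim W\le N$. Let $a_1,\dots,a_m$ be independent and $c$-spread in $E$. With probability at least $1-N2^{-\gamma m}$, every value of $\mu$ is a linear combination of values $\mu(y_1,\dots,y_m)$ in which $y_i=a_i$ for at least $\gamma m$ indices $i$.*

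*Proof.* Order the subsets of $\{1,\dots,m\}$ first by size, and then by $\sum_{i\in J}2^i$. This total order satisfies
$$I<J,\ i\notin J\quad\Longrightarrow\quad I\cup\{i\}<J\cup\{i\}.\tag{1}$$
Let $W_J$ be the span of the values $\mu(y_1,\dots,y_m)$ with $y_i=a_i$ for all $i\notin J$. Call $J$ *essential* if $W_J\not\subseteq\sum_{I<J}W_I$. There are at most $N$ essential sets, and their spaces $W_J$ together span all values of $\mu$. Let $p_J$ be the probability that $J$ is essential. Then $\sum_Jp_J\le N$.

We claim that
$$p_J\ge c\,p_{J\cup\{i\}}\qquad\text{for }i\notin J.\tag{2}$$
Put $Z=\sum_{I<J}W_{I\cup\{i\}}$, and let $\mathcal E$ be the event $W_{J\cup\{i\}}\not\subseteq Z$. Neither $Z$ nor $\mathcal E$ depends on $a_i$. By (1), $\mathcal E$ occurs whenever $J\cup\{i\}$ is essential.

Fix values of the $a_j$, $j\ne i$, for which $\mathcal E$ occurs. By multilinearity, the values of $a_i$ for which $W_J\subseteq Z$ form a subspace of $E$. This subspace is proper because $\mathcal E$ occurs. So $W_J\not\subseteq Z$ with conditional probability at least $c$. Since $Z\supseteq\sum_{I<J}W_I$, the set $J$ is then essential. This proves (2).

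Iterating (2) gives $p_I\ge c^{|J|-|I|}p_J$ for $I\subseteq J$. Therefore
$$N\ge\sum_{I\subseteq J}p_I\ge(1+c)^{|J|}p_J.$$
At most $2^{H(\gamma)m}$ sets have size greater than $(1-\gamma)m$, where $H$ is the binary entropy function. The probability that one of them is essential is at most
$$N\,2^{H(\gamma)m}(1+c)^{-(1-\gamma)m}.$$
Choose $\gamma$ so small that $H(\gamma)+\gamma\le(1-\gamma)\log(1+c)$. ∎

## 3. Short generating sets, spinning and sampling

**Proof of Theorem 2.** Put
$$\gamma=\gamma(\tfrac14),\qquad r=\lceil(2/\gamma)\ln N\rceil,\qquad m=\lceil\gamma^{-1}\log(rN/\varepsilon)\rceil.$$
Let $T_0$ consist of $1$ and the generators. For $0\le t<r$, form $T_{t+1}$ by appending $m$ elements to $T_t$. Each is the product of two fresh random subsums of $T_t$.

Let $E_t$ be the span of $T_t$, and let $L_t$ be the least $L\ge1$ with $E_t^L=A$. The powers of $E_0$ increase strictly until they reach $A$, so $L_0\le N$.

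Given $T_t$, the new elements are independent and $\frac14$-spread in $E_t^2$, by Lemma 4. Apply Lemma 5 to the product of $m$ factors from $E_t^2$. Except with probability $\varepsilon/r$, the space $E_t^{2m}$ is spanned by such products in which at least $\gamma m$ factors belong to $T_{t+1}$. Each of the other factors lies in $E_{t+1}^2$. Hence
$$E_t^{2m}\subseteq E_{t+1}^{\,2m-\lceil\gamma m\rceil}.$$
Cutting words into blocks of length $2m$ gives
$$L_{t+1}\le L_t-\gamma m\lfloor L_t/2m\rfloor\le(1-\gamma/2)L_t+\gamma m.$$
Thus $L_{t+1}-2m\le(1-\gamma/2)(L_t-2m)$. With probability at least $1-\varepsilon$ this holds for every $t$, and then
$$L_r\le2m+Ne^{-\gamma r/2}\le2m+1.$$
We have appended $rm$ products. ∎

**Proof of Theorem 3.** Apply Theorem 2 with $N=n^2$ and $\varepsilon=\frac12$. This gives a list $T$ of $k+O(\log^2n)$ matrices and a length bound $\ell=O(\log n)$. The cost of constructing $T$ is within the stated bound.

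Replace $U$ by $\sum_{t\in T}tU$ a total of $\ell$ times, computing a basis each time. Each step costs $O(|T|n^\omega)$. The result always lies between $U$ and $AU$, and it equals $AU$ with probability at least $\frac12$. Test whether it is invariant under the $x_i$, and start again if it is not.

The largest submodule in $U$ is the annihilator of the submodule of $V^*$ generated by $U^\perp$. It is found by applying the same algorithm to the transposed matrices.

The forward space of a weighted automaton is the submodule generated by its initial vector under the transition matrices. The backward space is defined dually. Two automata are equivalent exactly when the final vector of their difference automaton annihilates its forward space. Restricting an automaton to its forward space, and the result to its backward space, gives a minimal equivalent automaton [K, §§2–3]. Each restriction costs $O(kn^\omega)$ once a basis is known. ∎

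We call one use of Theorem 3 a **spin**.

**Lemma 6.** *Let $E$ be the span of a list $T$, and suppose $E^\ell=A$ with $\ell\ge2$. A $\frac14$-spread element of $A$ can be produced with $O(\ell\log^2\ell)$ multiplications and $O(|T|\ell\log^2\ell)$ additions in $A$.*

*Proof.* Put $w=\lceil\log 2\ell\rceil$, and start with the list $Y_0=(1)$. Let $Y_i$ consist of $w$ independent random subsums of the products $yt$, with $y\in Y_{i-1}$ and $t\in T$. By distributivity, each subsum needs at most $w$ multiplications. Output a random subsum of $Y_\ell$.

Fix a proper subspace $A'$ of $A$, and put $Z_i=\{y:yE^{\ell-i}\subseteq A'\}$. Then $1\notin Z_0$ and $Z_\ell=A'$. If $y\notin Z_{i-1}$, then $yt\notin Z_i$ for some $t\in T$. So if $Y_{i-1}\not\subseteq Z_{i-1}$, then $Y_i\subseteq Z_i$ has probability at most $2^{-w}$. Thus $Y_\ell\not\subseteq A'$ with probability at least $\frac12$. Now apply Lemma 4(i). ∎

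## 4. Splitting idempotents

From now on $F=\mathbb F_q$. Call a procedure **fast** if its expected cost is $\tilde O(kn^\omega+n^2\log q)$.

Put $\lambda=\lceil C_0\log n\rceil$, where $C_0$ is a large absolute constant. "With high probability" (**whp**) means with failure probability at most $(n\lambda)^{O(1)}2^{-\lambda}$. The implied constants here, and in "$O(\lambda)$ repetitions", do not depend on $C_0$. We may therefore choose $C_0$ last, to make the total failure probability small.

Run Theorem 2 with $N=n^2$ and $\varepsilon=2^{-\lambda}$, and assume that it succeeds. A **sample** is a fresh output of Lemma 6. For a nonzero subquotient $M$ of $V$, let $A_M$ be the image of $A$ in $\operatorname{End}_F(M)$. The image of a sample is $\frac14$-spread in $A_M$, and computing it is fast.

In this section fix $M$ and put $B=A_M$. Recall that a nonzero idempotent $e$ is *primitive* in $B$ if it is not a sum of two nonzero orthogonal idempotents. Equivalently, $eBe$ is local. Its residue ring is then a finite field.

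A **frame** is a list of pairs $(e,K)$ such that

- the elements $e$ are nonzero orthogonal idempotents of $B$ with sum $1$;
- each $K$ is a field with $Fe\subseteq K\subseteq eBe$.

We store a pair by a presentation $K=F[t]/(g)$ and a basis of $eM$ that identifies $eM$ with $K^r$.

### Two operations on frames

**The star operation.** For $c=\sum a_j\otimes b_j\in K\otimes_FK$ and $y\in eBe$, put
$$c\star y=\sum a_jyb_j.$$
The map $\Theta:K\otimes_FK\to\operatorname{End}_F(K)$ sending $a\otimes b$ to $x\mapsto a\operatorname{Tr}_{K/F}(bx)$ is an isomorphism of $K$-bimodules. Put $s=\Theta^{-1}(\mathrm{id})=\sum b_j\otimes b_j^*$, where $(b_j)$ and $(b_j^*)$ are dual bases for the trace form.

We have $(a\otimes1)s=(1\otimes a)s$ for $a\in K$. Also $\sum b_jb_j^*=1$, because $\operatorname{Tr}(a\sum b_jb_j^*)=\operatorname{Tr}(a)$ for all $a\in K$. Hence $y\mapsto s\star y$ is a linear projection onto the centralizer of $K$. This holds in $eBe$ and in each of its nonzero quotients.

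**Refinement.** Suppose $z\in eBe$ commutes with $K$. The commutative algebra $K[z]$ is a product of local rings, one for each irreducible factor $\pi$ of the minimal polynomial of $z$ over $K$. Let $e_\pi$ be the identity of that local ring, and let $K_\pi$ be its unique subfield that maps onto the residue field. Then $K_\pi$ is an extension of $Ke_\pi$ of degree $\deg\pi$. To *refine by $z$* is to replace $(e,K)$ by the pairs $(e_\pi,K_\pi)$.

**Lemma 7.** *Performing either operation once on every pair of a frame has expected cost $\tilde O(n^\omega+n^2\log q)$.*

*Proof.* We use two standard results over a finite field $K$.

- The Frobenius normal form of an $r\times r$ matrix, with a transformation matrix, takes $\tilde O(r^\omega)$ operations in $K$ [St].
- Factoring a polynomial of degree $r$ takes an expected $\tilde O(r^2\log|K|)$ operations in $K$ [GG, Ch. 14].

Let $\delta=[K:F]$ and $\nu=\dim_FeM=r\delta$. One operation in $K$ costs $\tilde O(\delta)$.

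An element $y\in eBe$ is an $r\times r$ array of elements of $\operatorname{End}_F(K)$. Under $\Theta^{-1}$, the star operation multiplies each entry by $c$ in $K\otimes K=F[t,t']/(g(t),g(t'))$. Such a multiplication costs $\tilde O(\delta^2)$. Applying $\Theta^{\pm1}$ is a $\delta\times\delta$ matrix multiplication, by the Gram matrix of the trace form or its inverse. The total is $\tilde O(r^2\delta^\omega)\le\tilde O(\nu^\omega)$.

To refine, regard $z$ as an $r\times r$ matrix over $K$. Compute its Frobenius form and factor its minimal polynomial. Chinese remaindering in the companion blocks gives bases of the spaces $e_\pi M$, in which $z$ is again a direct sum of companion blocks. So far the cost is $\tilde O(\nu^\omega+\nu^2\log q)$.

For each local factor $K[t]/(\pi^a)$, draw elements of its residue field until one generates that field over $F$. Each trial succeeds with probability at least $\frac12$. Let $g_\pi$ be the minimal polynomial of this generator over $F$. Lift the generator by Newton iteration to a root of $g_\pi$ in $K[t]/(\pi^a)$, and evaluate the lift on the companion blocks. The resulting matrix generates $K_\pi$, and its Frobenius form over $F$ gives the required basis of $e_\pi M$. The local factor has $F$-dimension at most $\dim e_\pi M$, so these steps cost $\tilde O((\dim e_\pi M)^\omega)$.

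Finally, the numbers $\nu$ sum to at most $n$. ∎

### The splitting procedure

**Lemma 8.** *Let $D$ be a finite extension of $F$, and let $d\ge2$. With probability at least $1/32$, a uniform element of $M_d(D)$ has two eigenvalues in $\overline F$ that are not conjugate over $F$.*

*Proof.* Put $u=|D|$. Suppose $d=2$. Since $[D:F]\le u/2$, there are at least $u^2/4$ unordered pairs of nonconjugate elements of $D$. Each is the spectrum of $u(u+1)$ matrices, so the probability is at least $\frac14$.

Now let $d\ge3$ and $d/2<j<d$. There are at least $u^j/(2j)$ monic irreducible polynomials $\pi$ of degree $j$ over $D$. We count the matrices whose characteristic polynomial is divisible by $\pi$ by choosing the $\pi$-primary component, its complement, and the action on each. Their number is
$$\frac{|GL_d(D)|}{|GL_j(D)|\,|GL_{d-j}(D)|}\cdot\frac{|GL_j(D)|}{u^j-1}\cdot u^{(d-j)^2}\ \ge\ \frac{|GL_d(D)|}{u^j}\ \ge\ \frac{u^{d^2-j}}4.$$
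These sets of matrices are disjoint as $j$ and $\pi$ vary. There are at least $d/4$ values of $j$, and each contributes probability at least $1/(8d)$. Each such matrix has eigenvalues of different degrees over $D$, and these cannot be conjugate over $F$. ∎

**Proposition 9 (Split).** *There is a fast procedure that takes nonzero orthogonal idempotents of $B$ with sum $1$ and returns a frame. Each input $e$ is the sum of some idempotents of the frame, called its children. Whp the following hold for every input $e$.*

*(i) In every quotient algebra of $B$ in which $e$ is neither zero nor primitive, at least two children of $e$ are nonzero.*

*(ii) If $e$ is primitive in $B$, then the frame contains a pair $(e,K)$ with $eBe=K\oplus\operatorname{rad}(eBe)$.*

Part (i) holds for all quotients simultaneously. We will apply it to quotients that depend on the output.

*Proof.* A *test quotient* for $e$ is a quotient algebra $Q$ of $eBe$ that is simple or is a product of two fields. The algebra $eBe$ acts faithfully on $eM$, so it has at most $\dim eM$ maximal ideals. Hence there are at most $n^2$ test quotients in all.

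Start from the frame of pairs $(e,Fe)$. Call $Q$ *split* if at least two of the current idempotents below $e$ have nonzero image in $Q$. This property persists under refinement. Every nonzero quotient of $eBe$ that is not local maps onto a test quotient that is not a field. So for (i) it suffices to split all test quotients that are not fields.

If $Q$ is not split, exactly one current pair $(e',K)$ has $e'\mapsto1\in Q$. Then $e'Be'$ maps onto $Q$, and $K$ embeds in $Q$. Call $Q$ *saturated* if it is split, or if this $K$ is its own centralizer in $Q$. In analysing $Q$ we identify elements with their images.

**Phase 1.** Repeat the following step $O(\lambda)$ times. Draw samples $y_1,y_2$. For each current pair $(e',K)$, put $z_i=s\star(e'y_ie')$, and refine by a random subsum $z$ of $z_1,z_2$.

We show that whp this saturates every $Q$. Suppose $Q$ is unsaturated before a step, and let $C\ne K$ be the centralizer of $K$ in $Q$. Then $z_1,z_2$ are independent and $\frac14$-spread in $C$.

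The algebra $C$ is semisimple. This is clear if $Q$ is commutative. If $Q=M_d(D)$, then $C=\operatorname{End}_{KD}(D^d)$, and $KD$ is a product of fields because it is a quotient of $K\otimes_FD$.

Let $\mathcal N$ be the set of elements of $C$ that differ from an element of $K$ by a nilpotent element. We claim that $\Pr[z\notin\mathcal N]\ge1/64$.

If $C$ is commutative, then $\mathcal N=K$ is a proper subspace, and the claim follows. Otherwise there is a surjection $\rho:C\to M_a(D')$, with $D'$ a field and $a\ge2$. It maps $K$ to scalars. If the characteristic divides $a$, then $\mathcal N$ lies in the proper subspace $\ker(\operatorname{tr}\circ\rho)$, and the claim follows again.

In the remaining case, let $\sigma_2$ be the second elementary symmetric function of the eigenvalues, and put
$$\Psi(y)=a^2\sigma_2(\rho y)-\binom a2(\operatorname{tr}\rho y)^2.$$
This quadratic map vanishes on $\mathcal N$. The bilinear map $\beta(y,y')=\Psi(y+y')-\Psi(y)-\Psi(y')$ is nonzero: it equals $-a^2$ when $\rho y$ and $\rho y'$ are the matrix units $E_{12}$ and $E_{21}$. By Lemma 4, $\beta(z_1,z_2)\ne0$ with probability at least $1/16$. In that event one of $z_1$, $z_2$, $z_1+z_2$ lies outside $\mathcal N$. This proves the claim.

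If $z\notin\mathcal N$, then its minimal polynomial over $K$, computed in $Q$, has two distinct irreducible factors or an irreducible factor of degree at least $2$. So the step splits $Q$ or at least doubles $[K:F]$.

The degree $[K:F]$ is at most $n$ and never decreases during Phase 1. Saturation also persists during Phase 1. Thus $\lfloor\log n\rfloor+1$ successful steps suffice, and whp $Q$ is saturated after $O(\lambda)$ steps.

**Phase 2.** Draw $O(\lambda)$ samples $y_j$. For each pair $(e',K)$, choose independent uniform $c_j\in K\otimes_FK$ and put
$$z=\sum_jc_j\star(e'y_je').$$
Replace $K$ by $Fe'$, and then refine by $z$.

Suppose $Q$ is saturated, is not split, and is not a field. Then $Q$ is not commutative, so $Q=M_d(D)$ with $d\ge2$. Since $K$ is its own centralizer, $K\supseteq D$ and $D^d$ is one-dimensional over $K$. Hence
$$Q\cong\operatorname{End}_D(K)=\bigoplus_{\sigma\in\operatorname{Gal}(K/D)}K\sigma.$$
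On $K\sigma$, the element $a\otimes b$ acts as multiplication by $a\sigma(b)$. So the summands are pairwise nonisomorphic simple $K\otimes_FK$-modules.

Whp, for each $\sigma$, some $y_j$ has a nonzero component in $K\sigma$. The $y_j$ then generate $Q$ as a $K\otimes_FK$-module. In that case $(c_j)\mapsto z$ is a surjective linear map onto $Q$, so $z$ is uniform in $Q$. By Lemma 8, refinement splits $Q$ with probability at least $1/32$.

**The procedure.** Run Phase 1 followed by Phase 2 a total of $O(\lambda)$ times, and finish with Phase 1. Whp every test quotient that is not a field becomes split, which gives (i). If $e$ is primitive, its residue field is a test quotient. It is saturated at the end, which gives (ii). The procedure is fast by Lemma 7. ∎

Whatever random choices are made, the output is a frame of $B$. Only properties (i) and (ii) can fail.

## 5. Eliminating primitive idempotents

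A **window** is a subquotient $W/U$, given by submodules $U\subset W$ of $V$ with
$$\dim U\le n/2<\dim W.$$
The module $V$ is a window. Given a window $M$ and a chain of submodules from $0$ to $M$, exactly one successive quotient is a window. Passing to it is called **narrowing** along the chain.

**Proposition 10 (Eliminate).** *There is a fast procedure that takes a window $M$ and nonzero orthogonal idempotents of $B=A_M$ with sum $1$. Whp it returns a window $L$ that is a subquotient of $M$, together with a true one of these two statements:*

- *$L$ is simple;*
- *every input idempotent that is primitive in $B$ annihilates $L$.*

*Proof.* The algebra $B$ stays fixed throughout. It acts on every subquotient of $M$.

**Step 1: sampling from part of the radical.** Run Split. Whp the primitive inputs are exactly those with one child, and they come with fields as in Proposition 9(ii). If there are none, return $M$.

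Call primitive idempotents $e,e'$ *equivalent* if they have nonzero images in the same simple factor of $B/\operatorname{rad}B$.

Suppose they are equivalent. Then $e'Be\not\subseteq\operatorname{rad}B$. For each $y\in e'Be\setminus\operatorname{rad}B$ there is $y'\in eBe'$ such that $y'y$ and $yy'$ are units of $eBe$ and $e'Be'$. So $y:eM\to e'M$ is bijective, and $e'\in BeB$.

If they are inequivalent, then $e'Be\subseteq\operatorname{rad}B$. Elements of $e'Be$ and $eBe'$ cannot then give bijections in both directions, since their composite is nilpotent.

Thus $O(\lambda)$ samples determine equivalence whp: test which of their square blocks $e'ye$ are invertible. If $n_r$ idempotents have rank $r$, the cost per sample is $O(\sum_rn_r^2r^\omega)=O(n^\omega)$.

Choose one pair $(f_i,K_i)$ from each equivalence class, and put
$$f=\sum f_i,\qquad R=fBf,\qquad J=f(\operatorname{rad}B)f.$$
A module annihilated by $f$ is annihilated by all primitive inputs. It therefore suffices to find a window that is simple or is annihilated by $f$.

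We have $R=(\bigoplus K_i)\oplus J$, and we can compute the projection onto $J$ as follows. For $y\in R$, let $\alpha_i\in K_i$ be congruent to $f_iyf_i$ modulo $J$. The element $s\star(f_iyf_i)$ commutes with $K_i$ and is also congruent to $\alpha_i$. Its minimal polynomial over $K_i$ is therefore a power of $t-\alpha_i$, which we compute and factor as in Lemma 7. The projection of $y$ is $y-\sum\alpha_i$.

By Lemma 4, we now have fast procedures for drawing $\frac14$-spread elements of $R$ and of $J$.

**Step 2: reaching a window annihilated by a small power of $J$.** Put $m=\lceil\lambda/\gamma(2^{-8})\rceil$ and $h=\lfloor\log n\rfloor+1$. Start with $J_0=J$. For $j=0,\dots,h$, let $G_j$ be a list of $m$ independent $2^{-8}$-spread elements of $J_j$, and define ideals of $R$ by
$$I_j=RG_jR,\qquad J_{j+1}=I_j^2.$$
We do not compute bases of these ideals. To draw from $J_{j+1}$, take $ygy'g'y''$, where $y,y',y''$ are $\frac14$-spread in $R$ and $g,g'$ are random subsums of $G_j$, all independent. This element is $2^{-8}$-spread by Lemma 4.

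Apply Lemma 5 to products of $m$ factors from $J_j$. Whp $J_j^m$ is spanned by products that contain a member of $G_j$, so $J_j^m\subseteq I_j$. Also $I_j\subseteq J^{2^j}$ by induction, and $J^n=0$. Thus
$$J^m\subseteq I_0,\qquad I_j^{2m}\subseteq I_{j+1}\quad(j<h),\qquad I_h=0.\tag{3}$$

Suppose the current window $L$ is annihilated by $I_{j+1}$. Using $2m$ spins, compute
$$L_0=L,\qquad L_{a+1}=BG_jL_a\quad(0\le a<2m).$$
These submodules satisfy $fL_{a+1}=I_jfL_a$ and $L_{a+1}=BfL_{a+1}$. By (3), $fL_{2m}=0$, and so $L_{2m}=0$. Each quotient $L_a/L_{a+1}$ is annihilated by $I_j$. Narrow along this chain.

Start with $L=M$ and do this for $j=h-1,\dots,0$. The final window is annihilated by $I_0$, and hence by $J^m$.

**Step 3: lowering the power.** Write $J^0=R$. Suppose the current window $L$ satisfies $J^aL=0$, with $1\le a\le m$. We find a window in $L$ that is simple or is annihilated by $J^{a-1}$. At most $m$ such rounds complete the proof.

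Choose a basis $v_1,\dots,v_b$ of $fL$ in which each vector lies in some $f_iL$. Narrow along
$$0\subseteq Bv_1\subseteq Bv_1+Bv_2\subseteq\dots\subseteq BfL\subseteq L.$$
By binary search this takes $O(\log n)$ spins. If the new window is $L/BfL$, it is annihilated by $f$ and we are done.

Otherwise the new window, again called $L$, equals $Bv$ for some nonzero $v=f_iv$. It is a quotient of $Bf_i$, and $f_i$ is primitive. Hence $L'=(\operatorname{rad}B)v$ is its unique maximal submodule.

To compute $L'$, take a nonzero $\varphi\in L^*$ with $\varphi=\varphi f$. Draw $O(\lambda)$ elements $y$ of $J$ as in Step 1. If one has $\varphi y\ne0$, replace $\varphi$ by $\varphi y$ and repeat with fresh elements. Since $J^aL=0$, there are fewer than $a$ replacements. At the end $\varphi=\varphi f\ne0$, and whp $\varphi J=0$. Then
$$\varphi(L')=\varphi\bigl(f(\operatorname{rad}B)fv\bigr)=\varphi(Jv)=0.$$
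So $L'$ is the largest submodule contained in $\ker\varphi$, and one spin finds it.

Narrow along $0\subseteq L'\subset L$. The quotient $L/L'$ is simple. The submodule $L'$ has $fL'=Jv$, so $J^{a-1}L'=J^av=0$.

The three steps use a polylogarithmic number of fast operations. ∎

## 6. Proof of Theorem 1

### A simple window

Split may cut only a small piece from an idempotent. We therefore cannot expect a few rounds of it to make all idempotents primitive. However, Eliminate replaces the algebra by a quotient, in which more idempotents can become primitive. The following counting argument shows that logarithmically many rounds suffice.

**Proposition 11.** *There is a fast procedure that whp finds a simple window.*

*Proof.* Let $h=\lfloor\log n\rfloor+1$. Start from the idempotent $1\in A$ and apply Split $h$ times, each time to the idempotents of the previous output. This gives a rooted tree of depth $h$. Each node above the last level is the orthogonal sum of its children. Each level has at most $n$ nodes.

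Put $M_0=V$. Apply Eliminate to $M_i$ and the leaves that are nonzero on $M_i$. Stop if it reports a simple window, and otherwise call its output $M_{i+1}$. Assume that all calls to Split and Eliminate succeed. We claim that we stop within $h$ calls to Eliminate.

If not, we obtain nonzero modules $M_0,\dots,M_h$, each a subquotient of the previous one. Every leaf that is primitive in $A_{M_i}$ annihilates $M_{i+1}$. Let $N_j$ be the number of nodes of depth $j$ that are nonzero on $M_{h-j}$. Then $N_0=1$.

Let $j<h$, let $e$ be a node counted by $N_j$, and put $M'=M_{h-j-1}$. Then $e$ is nonzero in $A_{M'}$. Suppose it were primitive there. Since $e$ is the orthogonal sum of the leaves below it, it would equal one of those leaves in $A_{M'}$. That leaf, and hence $e$, would annihilate $M_{h-j}$. This contradicts the choice of $e$.

So $e$ is not primitive in $A_{M'}$. By Proposition 9(i), at least two children of $e$ are nonzero on $M'$. Therefore $N_{j+1}\ge2N_j$, and $N_h\ge2^h>n$. This is impossible. ∎

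### Certifying simplicity

Let $M$ be a proposed simple module, and put $B=A_M$. Start with $e=1$. Apply Split to the nonzero members of $\{e,1-e\}$, and replace $e$ by a child of least rank. Stop when $e$ has only one child. This takes at most $\log n+1$ calls and yields a pair $(e,K)$.

Choose nonzero $v\in eM$ and nonzero $\varphi\in M^*e$. **Accept** $M$ if
$$\dim_KeM=1,\qquad Bv=M,\qquad\varphi B=M^*.$$
The last two conditions take one spin each.

If $M$ is simple, then $B\cong M_d(D)$ with $D=\operatorname{End}_A(M)$. Whp $e$ is primitive and $K=eBe\cong D$, in which case the test accepts.

Conversely, suppose the test accepts, and let $L$ be a submodule of $M$. Then $eL$ is a $K$-subspace of $eM$. If $eL=eM$, then $v\in L$, and so $L=M$. If $eL=0$, then $\varphi B$ annihilates $L$, and so $L=0$. This argument uses only that $(e,K)$ belongs to a frame. Acceptance is therefore always correct.

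This is Norton's test. A nonzero generator of $K$, acting as zero on $(1-e)M$, is an $f$-cyclic matrix in the sense of [GP].

### The composition series

An *attempt* consists of running Theorem 2, Proposition 11 and the test above. Abandon it if a step cannot be carried out, or if its cost exceeds a sufficiently large constant multiple of the stated bound. An attempt succeeds with probability at least $\frac12$, and we repeat until one does.

Spins are always correct. So we obtain submodules $U\subset W$, with $W/U$ certified simple and
$$\dim U\le n/2,\qquad\dim V/W<n/2.$$
Recurse on $U$ and $V/W$. Modules of dimension at most $1$ need no work. The recursion has depth $O(\log n)$, and the dimensions at each depth sum to at most $n$. The total expected cost, including the changes of basis, is $\tilde O(kn^\omega+n^2\log q)$. This proves (a).

### Isomorphisms and endomorphism fields

Nonisomorphic simple $A$-modules have different trace functions $A\to F$. Indeed, by Wedderburn's theorem, some element of $A$ acts as zero on one and as $\operatorname{diag}(\alpha,0,\dots,0)\in M_d(D)$ on the other, with $\operatorname{Tr}_{D/F}\alpha\ne0$.

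Draw $O(\lambda)$ samples, and group the composition factors by their dimensions and by the traces of these samples. Factors in different groups are certainly nonisomorphic. Whp factors in the same group are isomorphic.

Let $M_1,\dots,M_r$ be one group. Apply the first part of the simplicity test to the module $P=\bigoplus M_j$, obtaining a pair $(e,K)$ in $A_P$. Check that $\dim_KeM_j=1$ for every $j$. Choose nonzero vectors $v_j\in eM_j$ and a generator $\xi$ of $K$ over $F$. Spin the vector
$$(\xi v_1,v_1,v_2,\dots,v_r)\in M_1\oplus P,$$
and check that the resulting submodule has dimension $\dim M_1$.

Suppose the checks pass. The projection to the coordinate containing $v_1$ is onto, and hence bijective. So the submodule gives isomorphisms $M_1\to M_j$ with $v_1\mapsto v_j$, and an endomorphism $\theta$ of $M_1$ with $\theta v_1=\xi v_1$. Restriction to $eM_1$ embeds the field $\operatorname{End}_A(M_1)$ in $\operatorname{End}_K(eM_1)=K$, and it sends $\theta$ to $\xi$. Hence $\theta$ generates $\operatorname{End}_A(M_1)$.

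Conversely, suppose the $M_j$ are isomorphic. Then $A_P$ is simple. Whp $e$ is primitive, $K\cong\operatorname{End}_A(M_1)$, and $\dim_KeM_j=1$ for all $j$. Evaluation at $v_1$ is an injection $\operatorname{Hom}_A(M_1,M_j)\to eM_j$ between sets of size $|K|$, so it is a bijection. Every coordinate of our vector is therefore the image of $v_1$ under a homomorphism from $M_1$, and the checks pass.

Keep the value of $\lambda$ belonging to $n$ for all groups, so that whp they all pass. If one fails, repeat this subsection with fresh randomness. The dimensions of the modules $P$ sum to $n$, so the expected cost is again $\tilde O(kn^\omega+n^2\log q)$. This proves (b) and (c), and completes the proof of Theorem 1. ∎

## References

[ASS] M. Agrawal, C. Saha, N. Saxena, Quasi-polynomial hitting-set for set-depth-Δ formulas, *STOC 2013*.

[B] L. Babai, Local expansion of vertex-transitive graphs and random generation in finite groups, *STOC 1991*.

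[BLS] L. Babai, E. M. Luks, Á. Seress, Fast management of permutation groups I, *SIAM J. Comput.* 26 (1997), 1310–1342.

[CP] B. P. Corr, C. E. Praeger, Primary cyclic matrices in irreducible matrix subalgebras, arXiv:1401.1598.

[CPRM] D. Chistikov, R. Piórkowski, N. Rino, B. van der Merwe, Evaluating weighted automata: from the Boolean semiring to finite fields, arXiv:2607.00742.

[D] J. D. Dixon, Generating random elements in finite groups, *Electron. J. Combin.* 15 (2008).

[EG] W. Eberly, M. Giesbrecht, Efficient decomposition of associative algebras over finite fields, *J. Symbolic Comput.* 29 (2000), 441–458.

[FGS] M. A. Forbes, S. Ghosh, N. Saxena, Towards blackbox identity testing of log-variate circuits, *ICALP 2018*.

[GG] J. von zur Gathen, J. Gerhard, *Modern Computer Algebra*, 3rd ed., Cambridge University Press, 2013.

[GP] S. P. Glasby, C. E. Praeger, Towards an efficient Meat-axe algorithm using $f$-cyclic matrices: the density of uncyclic matrices in $M(n,q)$, *J. Algebra* 322 (2009); arXiv:1405.5631.

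[HR] D. F. Holt, S. Rees, Testing modules for irreducibility, *J. Austral. Math. Soc. Ser. A* 57 (1994), 1–16.

[IL] G. Ivanyos, K. Lux, Treating the exceptional cases of the MeatAxe, *Experiment. Math.* 9 (2000), 373–381.

[IMH] O. H. Ibarra, S. Moran, R. Hui, A generalization of the fast LUP matrix decomposition algorithm and applications, *J. Algorithms* 3 (1982), 45–56.

[K] S. Kiefer, Notes on equivalence and minimization of weighted automata, arXiv:2009.01217.

[KG] W. Keller-Gehrig, Fast algorithms for the characteristic polynomial, *Theoret. Comput. Sci.* 36 (1985), 309–317.

[P] R. A. Parker, The computer calculation of modular characters (the Meat-Axe), in *Computational Group Theory*, Academic Press, 1984, 267–274.

[R] L. Rónyai, Computing the structure of finite algebras, *J. Symbolic Comput.* 9 (1990), 355–373.

[Sh] Y. Shitov, An improved bound for the lengths of matrix algebras, *Algebra Number Theory* 13 (2019), 1501–1507.

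[St] A. Storjohann, Deterministic computation of the Frobenius form, *FOCS 2001*.
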